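\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\sD}{\mathsf D}
\newcommand{\Qpbar}{\overline{\Q}_p}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\obs}{obs}
\DeclareMathOperator{\tr}{tr}

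\begin{document}

\title[Endoscopic transfer for completed Hecke algebras]{Endoscopic transfer for completed Hecke algebras via stable cuspidal types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $p$-adic Hecke eigensystems transfer from an endoscopic group $H$ to a reductive group $G$ whenever both groups are compact at infinity, $G$ is quasi-split away from $p$, and the center of $H(\Q_p)$ is compact. The transfer is a homomorphism of completed Hecke algebras, and it exists for every prime $p$ and for groups of every type, including $E_8$. The proof combines congruences to stable cuspidal types with a $p$-adic division by the archimedean transfer factor. It does not interpolate a classical transfer, and it uses neither Galois representations nor the endoscopic classification.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

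\section{Introduction}

Langlands functoriality predicts that a homomorphism of $L$-groups $\xi:{}^LH\to{}^LG$ carries automorphic representations of $H$ to automorphic representations of $G$. It is expected to have a $p$-adic counterpart, in which the local obstructions at $p$ disappear:
\begin{itemize}
\item a Hecke eigensystem of $p$-adic automorphic forms on $H$ should be carried by $\xi$ to a Hecke eigensystem of $p$-adic automorphic forms on $G$.
\end{itemize}
See \cite[\S3.3.2]{Eme14} and the introductions to \cite{Lud17,FS21} for this circle of questions. Most known cases come from interpolating a classical transfer, and they concern groups of classical type.

We treat here the endoscopic case for groups of arbitrary type. Call a connected reductive group $G/\Q$ \emph{definite} if $G(\R)$ is compact. Groups over totally real fields are included by restriction of scalars. Fix a prime $p$ and the ring of integers $\cO$ of a sufficiently large finite extension of $\Q_p$. A \emph{tame level} is a compact open subgroup $U\subset G(\A_f^p)$, and we put
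\[
X_G(U):=G(\Q)\backslash G(\A_f)/U .
\]
For a sufficiently large finite set of primes $S$, the spherical Hecke algebra $\cH^S(G)$ over $\cO$ acts on the functions on this profinite set. The \emph{completed Hecke algebra} is
\[
\TT^S(G,U):=\varprojlim_{U_p,\,m}\ \mathrm{im}\Big(\cH^S(G)\to \mathrm{End}\,C\big(X_G(U)/U_p,\cO/p^m\big)\Big),
\]
where $U_p$ runs over the compact open subgroups of $G(\Q_p)$. Its continuous characters are the $p$-adic Hecke eigensystems of tame level $U$. They include the eigensystems of algebraic modular forms \cite{Gro99} of any weight and any level at $p$, in characteristic $0$ or $p$.

We say that $\xi$ \textbf{admits a $p$-adic transfer} from $H$ to $G$ if, for every tame level $U$ of $H$, there are a finite set $S$ and a tame level $U'$ of $G$ such that the map $\xi^*:\cH^S(G)\to\cH^S(H)$ given by the Satake isomorphism extends to a continuous homomorphism
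\[
\TT^S(G,U')\longrightarrow\TT^S(H,U).
\]
We call an $L$-embedding $\xi$ \textbf{endoscopic} if its image commutes with a semisimple element $s\in\hat G$ whose connected centralizer is $\xi(\hat H)$. The group $H$ may be any inner form of the endoscopic group.

\begin{theorem}\label{thm:main}
Let $G$ and $H$ be definite groups and let $\xi:{}^LH\to{}^LG$ be an endoscopic $L$-embedding. Assume that $G$ is quasi-split at all primes other than $p$ and that the center of $H(\Q_p)$ is compact. Then $\xi$ admits a $p$-adic transfer from $H$ to $G$.
\end{theorem}

The hypothesis on $G$ does not restrict its $L$-group, since every definite group has a definite inner form that is quasi-split away from $p$. The hypothesis on $H$ holds for all $p$ if $H$ is semisimple. This is the case for every elliptic endoscopic group of an inner form of a split adjoint group. For example, the theorem gives the transfers
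\[
C_4,\ B_3\times A_1\ \rightsquigarrow\ F_4,\qquad D_6\times A_1\ \rightsquigarrow\ E_7,\qquad D_8,\ E_7\times A_1\ \rightsquigarrow\ E_8
\]
for every $p$, with no condition on the eigensystem. For the transfer between inner forms, nothing is required of the center.

\begin{theorem}\label{thm:inner}
Let $G$ be a definite group that is quasi-split at all primes other than $p$, and let $H$ be a definite inner form of $G$. Then the identity of ${}^LG$ admits a $p$-adic transfer from $H$ to $G$.
\end{theorem}

Since $p$-adic transfers can be composed, we also reach subgroups that are not endoscopic.

\begin{corollary}\label{cor:maxrank}
Let $G$ and $H$ be totally definite inner forms of split semisimple groups over a totally real field, with $G$ split at all finite places not above $p$. If $\hat H$ is a subgroup of maximal rank in $\hat G$, then the inclusion admits a $p$-adic transfer from $H$ to $G$.
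\end{corollary}

\begin{remark}
For forms of finite slope, Chenevier \cite{Che05} interpolated the Jacquet--Langlands correspondence to a map of eigencurves. His method was applied to endoscopy for definite unitary groups by White \cite{Whi12} and Majumdar \cite{Maj14}, and to inner forms of $U(3)$ and of $\mathrm{SL}_2$ by Ludwig \cite{Lud14,Lud17}. General interpolation theorems are proved in \cite{Han17,JN19}. For completed Hecke algebras, transfers between quaternion algebras were constructed by Scholze \cite[Cor.~7.3]{Sch18} and Emerton--Pa\v{s}k\=unas \cite[\S5.2]{EP20}. Fintzen--Shin \cite{FS21} proved that forms supercuspidal at $p$ are dense for every definite group. They pointed out that this should give a $p$-adic transfer once a classical transfer of such forms is available.

All of these results take a classical transfer as input. For classical groups this can be drawn from \cite{Art13} and its extensions, and see \cite{Tak26} for recent progress on $G_2$. Treumann--Venkatesh \cite{TV16} need no classical input, but their method applies only modulo $p$, and to the fixed points of an automorphism of order $p$. For the transfers to $F_4$, $E_7$ and $E_8$ displayed above, we know of no earlier general result for odd $p$, even modulo $p$.
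\end{remark}

The proof of Theorem~\ref{thm:main} compares trace formulas in which the Hecke operator is allowed to converge $p$-adically. It has three main ingredients. The first is a congruence which lets us take the test function at $p$ to be cuspidal. The congruence goes back to \cite[\S7]{Sch18} and \cite{FS21}, and its use for simplifying a trace formula is a technique of Caraiani--Shin \cite{CS26}. We refine Beuzart-Plessis's construction of types \cite[App.~D]{FS21} so that the test function is also stable (Lemma~\ref{lem:types}). As in \cite{Kot88}, such a function removes the endoscopic terms for $H$. A sum over pure inner forms of $G$ then isolates the single endoscopic term that we want.

The second ingredient deals with the infinite place. Since $G(\R)$ is compact, the trivial weight on $G$ corresponds to a virtual character $\sD$ of $H$, which has degree zero if $s$ is not central. Forms on $H$ of different weights therefore contribute with opposite signs, and might cancel. We show that the trace is a $p$-adically bounded functional at $p$. This allows us to multiply $\sD$ by an arbitrary algebraic character. It follows that the multiplicity of an eigensystem which fails to transfer satisfies a difference equation in the weight.

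The third ingredient rules out nonzero solutions of this equation. We prove that, at a fixed level, an eigensystem occurs in only finitely many weights along the center and the classical factors of $H$ (Proposition~\ref{prop:weights}). This uses the Noetherian property of Iwasawa algebras, and a global comparison of Plancherel measures of the kind used in \cite{MS00} and \cite[App.~B]{GI14}.

\begin{remark}
We do not treat proper endoscopic groups whose center is isotropic at $p$, such as $U(a)\times U(b)$ at a split prime. The set $S$ produced by the proof contains auxiliary primes. We also do not claim that classical forms have classical transfers, and in general they should not: the local parameter at $p$ need not be relevant for $G(\Q_p)$.
\end{remark}

\section{Notation}\label{s:notation}

We fix an isomorphism $\C\cong\Qpbar$ and use it without comment. We write $\Gamma$ for the absolute Galois group of the base field, and $G^*$ for the quasi-split inner form of $G$. We let $\bT$ be the abstract maximal torus of $H$, with roots $\Phi_H$ and Weyl group $W_H$. An endoscopic embedding identifies $\bT$ with the maximal torus of $G$ over the algebraic closure, so that the root system $\Phi$ of $G$ contains $\Phi_H$. A \emph{virtual character} of the algebraic group $H$ is an element of $\C[\bT]^{W_H}$. Test functions are tacitly multiplied by a Haar measure, and test functions at different places are juxtaposed to denote their tensor product.

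\subsection{Local notation}\label{ss:local}

Let $F$ be a local field of characteristic zero. We write $O_\delta(f)$ and $SO_\delta(f)$ for the orbital and stable orbital integrals at a strongly regular element $\delta$, with centralizer $T_\delta$. Measures on tori are transported along stable conjugacy and admissible isomorphisms. We also write $SO_\gamma(f)$ for $\gamma\in G^*(F)$, with value zero if the stable class of $\gamma$ does not meet $G(F)$. The function $f$ is \emph{cuspidal} if $O_\delta(f)=0$ for all non-elliptic $\delta$. It is \emph{stable cuspidal} if in addition $O_\delta(f)$ depends only on the stable class of $\delta$.

Given $(H,s,\xi)$, let $\Delta(\gamma,\delta)$ be a transfer factor \cite{LS87}, including the term $\Delta_{IV}$. If $\gamma\in H^*(F)$ and $\delta\in G(F)$ are related, then $s$ determines an element $\kappa_\gamma\in\hat T_\delta^\Gamma$, and
\begin{equation}\label{eq:equivariance}
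\Delta(\gamma,\delta')=\langle\inv(\delta,\delta'),\kappa_\gamma\rangle^{-1}\Delta(\gamma,\delta)
\end{equation}
for $\delta'$ stably conjugate to $\delta$. A function $f'$ on $H(F)$ is a \emph{transfer} of $f$ if $SO_\gamma(f')=\sum_\delta\Delta(\gamma,\delta)O_\delta(f)$ for all strongly $G$-regular $\gamma$.

Let $F$ be non-archimedean. Every $f$ has a transfer to $H^*(F)$. If all data are unramified, then for a suitable normalization of $\Delta$ the function $\xi^*(f)$ is a transfer of each spherical $f$. These are the transfer theorem and the fundamental lemma \cite{Hal95,Wal97,Ngo10}. They also make unconditional the results that we quote from \cite{Art96,Hir04,Wal97}.

\subsection{Global notation}\label{ss:global}

For each reductive group over $\Q$ we fix hyperspecial subgroups $K_v$ at almost all primes $v$, by means of an integral model. The set $S$ always contains $p$. It is large enough that all data in sight are unramified outside $S$ and that all levels have a factor $K^S=\prod_{v\notin S}K_v$. We put $\Q_S=\prod_{v\in S}\Q_v$. Let $\cH_v(G)$ be the Hecke algebra of $K_v$ over $\cO$, so that $\cH^S(G)=\bigotimes_{v\notin S}\cH_v(G)$. We assume that $\cO$ contains the square roots of all units of $\Z_p$, so that the Satake isomorphism is defined over $\cO$.

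Suppose that $j:G'\to G$ has central kernel and normal image. For almost all $v$, it maps each $K'_v$-orbit in $G'(\Q_v)/K'_v$ bijectively onto a $K_v$-orbit in $G(\Q_v)/K_v$. This defines a homomorphism
\[
j_*:\cH_v(G')\to\cH_v(G),
\]
which corresponds to the dual map ${}^LG\to{}^LG'$. For $g\in G(\Q_S)$, pulling back functions along $x\mapsto j(x)g$ intertwines $j_*(t)$ with $t$ for all $t\in\cH^S(G')$.

For an algebraic representation $V$ of $G_\C$, let $\cA(G,V)$ be the space of functions $\phi:G(\A_f)\to V$, right invariant under some open subgroup, such that $\phi(\gamma g)=\gamma\phi(g)$ for $\gamma\in G(\Q)$. We omit $V$ when it is trivial. If $G$ is definite, then $\cA(G,V)$ is an admissible unitary representation of $G(\A_f)$, and the trace formula reads
\begin{equation}\label{eq:selberg}
\tr\big(f\mid\cA(G,V)\big)=\sum_{\gamma}\mathrm{vol}\big(G_\gamma(\Q)\backslash G_\gamma(\A_f)\big)\,O_\gamma(f)\tr(\gamma\mid V).
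\end{equation}
The sum runs over the conjugacy classes in $G(\Q)$ and has finitely many nonzero terms. We define $\tr(f\mid\cA(G,\chi))$ for a virtual character $\chi$ by linearity.

If $\phi\in\cA(G,V)$ has tame level $U$ and $\ell$ is a linear form on $V$, then
\begin{equation}\label{eq:avatar}
g\longmapsto\ell\big(g_p^{-1}\phi(g)\big)
\end{equation}
is a continuous function on $G(\Q)\backslash G(\A_f)/U$ with values in a finite extension of $\Q_p$. This construction is Hecke equivariant. For definite $G$, the eigensystem of any eigenform $\phi$ therefore extends to a continuous character of $\TT^S(G,U)$.

Finally, $H^1(\Q,G_{\mathrm{ad}})\to\bigoplus_{v\neq p}H^1(\Q_v,G_{\mathrm{ad}})$ is surjective by \cite[Thm.~1.2, Prop.~2.6]{Kot86}. Hence every definite group has a definite inner form that is quasi-split away from $p$.

\section{Completed Hecke algebras}\label{s:hecke}

This section deduces the theorems of the introduction from three statements that are proved later: the existence of stable types (\S\ref{s:local}), an identity of traces (\S\ref{s:trace}), and a finiteness property of weights (\S\ref{s:weights}). All groups over $\Q$ in this section are definite.

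To say that $\xi$ admits a $p$-adic transfer is to say that each map $\cH^S(G)\to\TT^S(H,U)$ is continuous, for some $S$, in the topology induced by some $\TT^S(G,U')$. This continuity persists when $S$ is enlarged, $U'$ is shrunk, or $U$ is enlarged. In particular, $p$-adic transfers can be composed.

\subsection{Integrality of the Satake transfer}\label{ss:integrality}

Let $\xi:{}^LH\to{}^LG$ be endoscopic. Every complex conjugation acts on the based root datum of a definite group by $-w_0$. So the compositum $L$ of $\Q(i)$ and the splitting fields of $G^*$ and $H^*$ is a CM field, Galois over $\Q$. Complex conjugation acts on $Z(\hat H)$ by inversion and fixes $s$, so that
\[
s^2=1 .
\]

\begin{lemma}\label{lem:integral}
If $\cO$ is large enough, then $\xi^*\cH_v(G)\subset\cH_v(H)$ for all $v\notin S$.
\end{lemma}

\begin{proof}
For $w$ in the Weil group $W_L$ we have $\xi(w)=b(w)\times w$ with $b(w)\in Z(\hat H)$. Each character $\mu$ of $Z(\hat H)$ thus gives a Hecke character $\mu\circ b$ of $L$. At an infinite place $b(\bar z)=b(z)^{-1}$, so the local component of $\mu\circ b$ is a power of $z/|z|$. Hence $(\mu\circ b)^2$ is algebraic. Put $d=[L:\Q]$. It follows that the numbers $\mu(b(\mathrm{Fr}_v^d))^2$, for all $\mu$ and all $v\notin S$, are $p$-adic units in a single number field. A $p$-adic field has finitely many extensions of a given degree, so we may assume that $\cO$ contains all their $2d$-th roots.

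Under the Satake isomorphism, $\cH_v(G)$ has an $\cO$-basis consisting of the functions $x\mapsto\tr(x\rtimes\mathrm{Fr}_v\mid V_\lambda)$ on $\hat\bT$. Here $\lambda$ runs over the Frobenius-invariant dominant weights of $\hat G$, and $\mathrm{Fr}_v$ fixes the highest weight line of $V_\lambda$. The image of such a function under $\xi^*$ is
\[
x\longmapsto\sum_\mu\mu(x)\tr\big(\xi(\mathrm{Fr}_v)\mid V_\lambda[\mu]\big),
\]
summed over the weight spaces that are stable under $\xi(\mathrm{Fr}_v)$. The $d$-th power of $\xi(\mathrm{Fr}_v)$ acts on $V_\lambda[\mu]$ by $\mu(b(\mathrm{Fr}_v^d))$, so all coefficients lie in $\cO$.
\end{proof}

\subsection{Enlarging the center}\label{ss:center}

The next two lemmas will let us assume that the centralizer of $s$ is connected.

\begin{lemma}\label{lem:restriction}
Let $j:G'\to G$ have central kernel and normal image.
\begin{enumerate}
\item The dual map ${}^LG\to{}^LG'$ admits a $p$-adic transfer from $G$ to $G'$.
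\item Suppose that $j$ is injective, and let $U'$ be a tame level of $G'$. Then there are $S$ and a tame level $U$ of $G$ such that $\cH^S(G')\to\TT^S(G',U')$ is continuous for the topology induced from $\TT^S(G,U)$ by $j_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $U$ be a tame level of $G$ and let $K_p\subset G(\Q_p)$ be compact open. For large $S$, the finite set $X_G(U)/K_p$ has representatives $g_i\in G(\Q_S)$. Let $\phi$ be a function on $X_G(U)/U_p$, with $U_p$ normal in $K_p$. It is determined by the functions $x\mapsto\phi(j(x)g_ik)$ for $k\in K_p$. These have a tame level $U'$ depending only on $U$ and the $g_i$, and a level $U'_p$ at $p$ independent of $\phi$ and $k$. If $t$ kills $C(X_{G'}(U')/U'_p,\cO/p^m)$, then $j_*(t)$ kills $C(X_G(U)/U_p,\cO/p^m)$.

(2) After shrinking $U'$, we can choose $U$ with $U'=U\cap G'(\A_f^p)$. Then $X_{G'}(U')\to X_G(U)$ is injective. Indeed, if $x'=\gamma xu$ with $x,x'\in G'(\A_f)$, $\gamma\in G(\Q)$ and $u\in U$, then the component at $p$ shows that $\gamma\in G'(\Q)$, and so $u\in U'$. Every locally constant function on $X_{G'}(U')$ therefore extends to one on $X_G(U)$. As restriction is Hecke equivariant, the claim follows.
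\end{proof}

\begin{lemma}\label{lem:connected}
Let $(G,H,\xi,s)$ satisfy the hypotheses of Theorem~\ref{thm:main}. There is a quadruple $(G_1,H_1,\xi_1,s_1)$ satisfying the same hypotheses, together with embeddings $G\to G_1$ and $H\to H_1$ with normal images, such that $\xi_1$ lifts $\xi$ and the centralizer of $s_1$ in $\hat G_1$ is connected.
\end{lemma}

\begin{proof}
Put $\tilde G=\hat G_{\mathrm{sc}}\times Z(\hat G)^\circ$, and let $C$ be the finite kernel of $\tilde G\to\hat G$. Lift $s$ to $\tilde s\in\tilde G$. For the Galois action induced by $\xi$, the formula $a(\sigma)=\sigma(\tilde s)\tilde s^{-1}$ defines a cocycle of $\Gal(L/\Q)$ with values in $C$. Complex conjugation $c$ acts on $C$ by inversion.

Write $\Hom(C,\C^\times)$ as a quotient of a free module of finite rank over the ring $\Z[\Gal(L/\Q)]/(1+c)$. Dually, $C$ embeds in a complex torus $\hat R_0$. By Shapiro's lemma $H^1(\Gal(L/\Q),\hat R_0)=0$, so $a(\sigma)=\sigma(r)r^{-1}$ for some $r\in\hat R_0$. The element $r^{|C|}$ is invariant, hence of order at most $2$. So $C$ and $r$ are killed by $n=2|C|$.

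Choose a real abelian field $F'$ such that the image $B$ in $\Gamma'=\Gal(F'/\Q)$ of a decomposition group of $L$ above $p$ has order divisible by $n$. Let $\hat R$ be the kernel of the map $\hat R_0^{\Gamma'}\to\hat R_0^{\Gamma'/B}$ which multiplies the coordinates in each coset. Here the exponents denote products of copies of $\hat R_0$, and the Galois group acts both on $\hat R_0$ and on the index sets. Then $\hat R$ is a torus on which $c$ acts by inversion, and it has no nonzero cocharacter fixed by the decomposition group at $p$. It contains the $n$-torsion of $\hat R_0$, embedded diagonally, and hence $C$ and $r$.

Put $\hat G_1=(\tilde G\times\hat R)/\{(x,x^{-1}):x\in C\}$ and $s_1=(\tilde s,r^{-1})$. The group $\hat G_1$ is a central extension of $\hat G$ by $\hat R$, and its derived group is simply connected. By Steinberg's theorem the centralizer of $s_1$ is connected, so it is the preimage $\hat H_1$ of $\hat H$. Homomorphisms from $W_\Q$ to an $L$-group lift through central extensions by tori \cite[\S\S7--8]{Lab85}, so $\xi|_{W_\Q}$ lifts to $\hat G_1\rtimes W_\Q$. The lift fixes $s_1$ and preserves the pinning of $\hat H_1$. This defines ${}^LH_1$ and $\xi_1$.

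Let $G_1$ and $H_1$ be the groups with these $L$-groups whose adjoint groups are those of $G$ and $H$. They are extensions of the torus $R$ by $G$ and $H$. Since $R$ is anisotropic at $\infty$ and at $p$, the hypotheses are preserved.
\end{proof}

\subsection{Congruences and a bound for traces}\label{ss:congruences}

Fix a torsion-free compact open subgroup $K_p\subset H(\Q_p)$. It acts freely on each $X_H(U)$, because the stabilizers are finite. The next proposition follows the argument of \cite[\S7]{Sch18} and \cite{FS21}, with the types supplied by Lemma~\ref{lem:types}.

\begin{prop}\label{prop:density}
Let $t\in\TT^S(H,U)$ be nonzero. There are an irreducible constituent $\pi$ of $\cA(H)$ and a stable cuspidal function $\varphi$ supported in $K_p$ such that
\begin{enumerate}
\item $\pi^U\neq0$, and $t$ acts on $\pi^U$ by a nonzero scalar;
\item $\varphi$ has nonnegative trace on every irreducible representation of $H(\Q_p)$, and positive trace on $\pi_p$.
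\end{enumerate}
\end{prop}

\begin{proof}
Write $X=X_H(U)$. Choose $m$ and $U_p\subset K_p$ such that $t$ is nonzero on $C(X/U_p,\cO/p^m)$. Apply Lemma~\ref{lem:types} to obtain $J\subset U_p$ and $\psi:J\to\Z/p^m$. Put
\[
A_m=\cO[x]/(1+x+\dots+x^{p^m-1}),
\]
and let $M$ be the module of functions $\phi:X\to A_m$ with $\phi(yu)=x^{\psi(u)}\phi(y)$ for $u\in J$. Since $J$ acts freely and $A_m/(x-1)=\cO/p^m$, the module $M$ surjects onto $C(X/J,\cO/p^m)$. So $t$ is nonzero on $M$. Now $M$ is free over $\cO$, and $M\otimes_\cO\Qpbar$ is the sum of the $(J,\omega\circ\psi)$-isotypic parts of $\cA(H)^U$ over the nontrivial characters $\omega$ of $\Z/p^m$. Hence $t$ is nonzero on a constituent $\pi$ containing some $\omega\circ\psi$. Take for $\varphi$ the function attached to $\omega$ by Lemma~\ref{lem:types}.
\end{proof}

Let $Y$ be the image of $K_p$ in $(\bT/W_H)(\Q_p)$. It is compact. Virtual characters of $H$ define continuous $\Qpbar$-valued functions on $Y$, and functions on $Y$ define class functions on $K_p$. If $\varphi$ is stable cuspidal with support in $K_p$, and $h$ is locally constant on $Y$, then $h\varphi$ is again stable cuspidal.

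\begin{lemma}\label{lem:bounded}
Fix test functions $f'$ on $H(\Q_{S\smallsetminus p})$ and $\varphi$ on $K_p$. There is a constant $B$ with the following property. For every $g\in\cH^S(H)$ there is a finitely supported function $a_g:Y\to\Qpbar$, with $|a_g|_p\le B$, such that
\[
\tr\big(g\,f'\,(h\varphi)\mid\cA(H,\chi)\big)=\sum_{y\in Y}a_g(y)h(y)\chi(y)
\]
for all locally constant functions $h$ on $Y$ and all virtual characters $\chi$.
\end{lemma}

\begin{proof}
Grouping the terms of \eqref{eq:selberg} by their image in $Y$ defines $a_g$. Each value of $a_g$ is the left side for $\chi=1$ and a suitable characteristic function $h$. We bound this trace.

Let $f'$ be bi-invariant under the tame level $U$. After scaling $f'$, the operator $b=gf'$ preserves the $\overline\Z_p$-valued functions on $X_H(U)$ for every $g$. As $b$ commutes with $K_p$ and $h$ is a class function, we may replace $\varphi$ by its average under conjugation by $K_p$. After scaling again, $\varphi$ takes values in $\overline\Z_p$ and $K_p$ has volume one.

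Let $h\varphi$ factor through the finite quotient $Q=K_p/K'$. The module $C(X_H(U)/K',\overline\Z_p)$ is free over $\overline\Z_p[Q]$, so $b$ is given by a matrix over this group ring. The trace of $x\mapsto uxk$ on $\overline\Z_p[Q]$ is the number of $x\in Q$ with $k=x^{-1}u^{-1}x$. Its average over $k\in Q$ against the class function $h\varphi$ is $(h\varphi)(u^{-1})$. So our trace is an integral combination of values of $h\varphi$.
\end{proof}

\subsection{Proofs of the main results}\label{ss:main}

Let $G$ be quasi-split away from $p$. We consider two situations.
\begin{itemize}
\item[\textbf{(I)}] $H$ is an inner form of $G$, and $\xi$ is the identity.
\item[\textbf{(II)}] $\xi$ is endoscopic, the centralizer of $s$ is connected, $H$ is quasi-split away from $p$, and the center of $H(\Q_p)$ is compact.
\end{itemize}
The following proposition is proved in \S\ref{s:trace}.

\begin{prop}\label{prop:comparison}
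Assume \textup{(I)} or \textup{(II)}, and let $U=\prod_vU_v$ be a tame level of $H$. There exist
\begin{itemize}
\item a finite set $S$, a tame level $U_1\subset U$, and a family of $U_1$-bi-invariant test functions $f'_\nu$ on $H(\Q_{S\smallsetminus p})$,
\item finitely many definite inner forms $G_z$ of $G$, with tame levels $U_z$,
\item a virtual character $\sD$ of $H$ which divides $\prod_{\alpha\in\Phi\smallsetminus\Phi_H}(1-e^\alpha)$ in $\C[\bT]$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item Let $\pi_1,\dots,\pi_r$ be irreducible representations of $H(\Q_{S\smallsetminus p})$, one of which has nonzero $U$-invariants, and let $a_1,\dots,a_r>0$. Then $\sum_ia_i\tr\pi_i(f'_\nu)\neq0$ for some $\nu$.
\item For every $\nu$ and every stable cuspidal function $\varphi$ on $H(\Q_p)$, there are $U_z$-bi-invariant test functions $f_z$ on $G_z(\Q_S)$ such that, for all $g\in\cH^S(G)$,
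\[
\sum_z\tr\big(g\,f_z\mid\cA(G_z)\big)=\tr\big(\xi^*(g)\,f'_\nu\,\varphi\mid\cA(H,\sD)\big).
\]
\end{enumerate}
In case \textup{(I)} the only $G_z$ is $G$, and $\sD=1$.
\end{prop}

Let $\Phi_H^{\mathrm{ex}}\subset\Phi_H$ consist of the roots of those $\Q$-simple factors of $H$ that are of exceptional type or of trialitarian type $D_4$. Let $k$ be the order of the center of $H_{\mathrm{sc}}$, and put $\Lambda=kX^*(\bT)$. The next proposition is proved in \S\ref{s:weights}.

\begin{prop}\label{prop:weights}
Fix a compact open subgroup $\cU\subset H(\A_f)$ and, for each $v\notin S$, a finite set $\Sigma_v$ of Satake parameters for $H$. Consider the dominant weights $\mu\in\Lambda+\Z\Phi_H$ such that $\cA(H,V_\mu)^{\cU}$ contains an eigenform whose Satake parameter lies in $\Sigma_v$ for all $v\notin S$. These weights have finite image in $X^*(\bT)_\Q/\Q\Phi_H^{\mathrm{ex}}$.
\end{prop}

The proposition gives no information along the exceptional factors, but we will not need any.

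\begin{lemma}\label{lem:roots}
No root $\alpha\in\Phi\smallsetminus\Phi_H$ lies in $\Q\Phi_H^{\mathrm{ex}}$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the irreducible component of $\Phi$ containing $\alpha$. As $s^2=1$, the dual of $\Psi\cap\Phi_H$ is the root system of the fixed points of a nontrivial inner involution of a simple group of type $\Psi^\vee$. We use the list of these subsystems \cite{BdS49}. A component of type $D_4$ occurs only as a coordinate subsystem of $B_n$ with $n\ge4$ or of $D_n$ with $n\ge5$. All automorphisms of these root systems are signed permutations, so such a component is not trialitarian. The only exceptional components are $E_6\subset E_7$ and $E_7\subset E_8$. Both are Levi subsystems, so they contain every root of $\Psi$ in their span.
\end{proof}

\begin{thm}\label{thm:core}
In the setting of Proposition~\ref{prop:comparison}, the map $\cH^S(G)\to\TT^S(H,U)$ is continuous for the topology induced by $\prod_z\TT^S(G_z,U_z)$.
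\end{thm}

\begin{proof}
Let $\mathcal R$ be the closure of the image of $\cH^S(G)$ in
\[
\prod_z\TT^S(G_z,U_z)\times\TT^S(H,U_1).
\]
As $\mathcal R$ is compact, it suffices to show that an element $t\in\mathcal R$ which vanishes in every $\TT^S(G_z,U_z)$ also vanishes in $\TT^S(H,U)$. Suppose that it does not, and let $\pi$ and $\varphi$ be given by Proposition~\ref{prop:density}.

Each eigenform on $H$ of tame level $U_1$ defines, through $\xi^*$, a character $c$ of $\cH^S(G)$, which extends continuously to $\mathcal R$. Let $c_0$ be the character defined by $\pi$. For a virtual character $\chi$, let $m_c(\chi)$ be the trace of $f'_\nu\varphi$ on the $c$-eigenspace of $\cA(H,\chi)^{K^S}$. For fixed $\chi$ it vanishes for almost all $c$. By the positivity of $\varphi$ and Proposition~\ref{prop:comparison}(1), we can choose $\nu$ so that
\begin{equation}\label{eq:nonzero}
m_{c_0}(1)\neq0 .
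\end{equation}

We claim that
\begin{equation}\label{eq:ideal}
m_{c_0}(\chi\sD)=0\quad\text{for every virtual character }\chi.
\end{equation}
Choose $t_n\in\cH^S(G)$ converging to $t$, and let $g\in\cH^S(G)$. Let $a_n$ be the function attached by Lemma~\ref{lem:bounded} to $\xi^*(t_ng)$, $f'_\nu$ and $\varphi$. For locally constant $h$ on $Y$, Proposition~\ref{prop:comparison}(2) applied to $h\varphi$ gives
\[
\sum_ya_n(y)h(y)\sD(y)=\sum_z\tr\big(t_ng\,f_z\mid\cA(G_z)\big),
\]
with $f_z$ independent of $n$. The right side tends to zero $p$-adically, since $t_n\to0$ in each $\TT^S(G_z,U_z)$. The $a_n$ are uniformly bounded, and $\chi$ is a uniform limit of locally constant functions on $Y$. By the ultrametric inequality, $\sum_ya_n(y)\chi(y)\sD(y)$ also tends to zero. By Lemma~\ref{lem:bounded}, this sum equals $\sum_cc(t_n)c(g)m_c(\chi\sD)$. Therefore
\[
\sum_cc(t)\,c(g)\,m_c(\chi\sD)=0\qquad\text{for all }g\in\cH^S(G).
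\]
Distinct characters of $\cH^S(G)$ are linearly independent and $c_0(t)\neq0$, so \eqref{eq:ideal} follows. In case (I) this already contradicts \eqref{eq:nonzero}.

Assume (II). For any $\mu\in X^*(\bT)$, let $\chi_\mu$ be given by the Weyl character formula for $H$. It is either zero or, up to sign, the character of $V_{w(\mu+\rho)-\rho}$ for some $w\in W_H$, where $\rho$ is the half-sum of the positive roots of $H$. Define $n(\mu)=m_{c_0}(\chi_\mu)$ for $\mu\in\Lambda$. At each $v\notin S$, only finitely many Satake parameters for $H$ lie above that of $c_0$. So Proposition~\ref{prop:weights} shows that the support of $n$ has finite image in $X^*(\bT)_\Q/\Q\Phi_H^{\mathrm{ex}}$.

The virtual character $\prod_{\alpha\in\Phi\smallsetminus\Phi_H}(1-e^{k\alpha})$ is a multiple of $\sD$. For any virtual character $\sum_\beta b_\beta e^\beta$ we have $\chi_\mu\sum_\beta b_\beta e^\beta=\sum_\beta b_\beta\chi_{\mu+\beta}$. Hence \eqref{eq:ideal} gives
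\[
\prod_{\alpha\in\Phi\smallsetminus\Phi_H}(1-\tau_\alpha)\,n=0,
\]
where $\tau_\alpha$ is translation by $k\alpha$. Each $1-\tau_\alpha$ preserves the space of functions on $\Lambda$ whose support has finite image modulo $\Q\Phi_H^{\mathrm{ex}}$. It is injective on that space, because $k\alpha$ has infinite order in the quotient by Lemma~\ref{lem:roots}. Thus $n=0$. But $n(0)=m_{c_0}(1)$, and this contradicts \eqref{eq:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:inner}]
Theorem~\ref{thm:inner} is case (I) of Theorem~\ref{thm:core}. Applying it to each $G_z$ and using case (II), we obtain Theorem~\ref{thm:main} under the hypotheses (II). The assumption that $H$ is quasi-split away from $p$ is removed by a second application of Theorem~\ref{thm:inner}, now to $H$ and a definite inner form of $H$ with that property.

In general, take $(G_1,H_1,\xi_1)$ as in Lemma~\ref{lem:connected}, and let $U$ be a tame level of $H$. By the case just proved and Lemma~\ref{lem:restriction}(1), the composite
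\[
\cH^S(G)\xrightarrow{\ j_*\ }\cH^S(G_1)\xrightarrow{\ \xi_1^*\ }\cH^S(H_1)\longrightarrow\TT^S(H_1,U'')
\]
is continuous for any given tame level $U''$ of $H_1$, for suitable $S$ and a suitable tame level of $G$. We have $\xi_1^*\circ j_*=j_*\circ\xi^*$. Choosing $U''$ by Lemma~\ref{lem:restriction}(2), we conclude that $\cH^S(G)\to\TT^S(H,U)$ is continuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maxrank}]
We use induction on $\dim\hat G-\dim\hat H$, starting from Theorem~\ref{thm:inner}. By \cite{BdS49}, $\hat H$ is the connected centralizer of its center. If $\hat H\neq\hat G$, we can therefore choose $s\in Z(\hat H)$ that is not central in $\hat G$. Its connected centralizer $\hat G'$ contains $\hat H$, so it is semisimple. The Weyl group of $\hat G'$ contains $-1$, because that of $H$ does. So the split group dual to $\hat G'$ has a totally definite inner form $G'$ that is split away from $p$. We transfer from $H$ to $G'$ by induction, and from $G'$ to $G$ by Theorem~\ref{thm:main}.
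\end{proof}

\section{Some local harmonic analysis}\label{s:local}

We now construct the local test functions needed for Proposition~\ref{prop:comparison}. The notation is that of \S\ref{ss:local}, and the base field $F$ is non-archimedean except in Lemma~\ref{lem:real}.

\subsection{Cuspidal functions}\label{ss:cuspidal}

Cuspidal functions can be transferred in the reverse direction. This is \cite[\S\S2--3, Prop.~3.5]{Art96}; see also \cite[I.4.12]{MW16}.

\begin{thm}[Arthur]\label{thm:adjoint}
Let $H$ be an inner form of an elliptic endoscopic group of $G$, and let $\varphi$ be a cuspidal function on $H(F)$. There is a cuspidal function $\varphi^G$ on $G(F)$ such that
\[
O_\delta(\varphi^G)=d(\delta)^{-1}\sum_\gamma\Delta(\gamma,\delta)^{-1}SO_\gamma(\varphi)
\]
for elliptic $\delta$. Here $\gamma$ runs over the stable classes related to $\delta$, and $d(\delta)$ is the number of conjugacy classes in the stable class of $\delta$.

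Suppose that $H$ is quasi-split, and let $H'$ be another endoscopic group, with transfer factor $\Delta'$. Then $\sum_a\eta_a\cdot(\varphi\circ a)$ is a transfer of $\varphi^G$ to $H'$. The sum is over the finitely many equivalences $a:H'\to H$ of endoscopic data, up to inner automorphisms. The function $\eta_a$ is defined by $\Delta'(\gamma,\delta)=\eta_a(\gamma)\Delta(a\gamma,\delta)$, and it is a constant multiple of a character of $H'(F)$.
\end{thm}

The pair $(J,\psi)$ in the next lemma is constructed as in \cite[App.~D]{FS21}. What we add is the stable function.

\begin{lemma}\label{lem:types}
Let $H$ be a reductive group over $\Q_p$, let $U_p\subset H(\Q_p)$ be a compact open subgroup, and let $m\ge1$. There are a compact open subgroup $J\subset U_p$ and a smooth homomorphism $\psi:J\to\Z/p^m$ with the following property. For each nontrivial character $\omega$ of $\Z/p^m$, there is a stable cuspidal function $\varphi$ supported in $U_p$ such that
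\[
\tr\pi(\varphi)\ge\dim\Hom_J(\omega\circ\psi,\pi)
\]
for every irreducible smooth representation $\pi$ of $H(\Q_p)$.
\end{lemma}

\begin{proof}
Fix a nondegenerate invariant symmetric form on $\mathfrak h=\mathrm{Lie}\,H(\Q_p)$, and an additive character $e$ of $\Q_p$ with kernel $\Z_p$. Choose a regular elliptic $X\in\mathfrak h$, and a lattice $L_0$ so small that $\Z_p^\times X+L_0$ consists of regular elliptic elements. Let $L$ be the dual of the lattice $L^\vee=\Z_pX+L_0$. Write $\omega(x)=e(ux/p^j)$ with $u\in\Z_p^\times$ and $1\le j\le m$. The coset $up^{-j}X+L^\vee$ consists of regular elliptic elements. Let $g_0$ be its characteristic function.

For regular $Y$, sum the integrals $O_{Y'}(g_0)$ over the conjugacy classes $Y'$ in the stable class of $Y$, other than that of $Y$ itself. This defines a nonnegative, locally constant, compactly supported function on the space of regular elliptic classes. The map from the regular set to the space of its classes is a submersion. So this function is the orbital integral of some $g_1\ge0$ with compact support in the regular elliptic set. The orbital integrals of $g=g_0+g_1$ are constant on stable classes.

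We claim that the Fourier transform $\hat g$ is stable cuspidal. It is cuspidal because $g$ vanishes on all proper parabolic subalgebras. Let $A_H$ be the split part of the center, and give $T(\Q_p)/A_H(\Q_p)$ volume one for each elliptic torus $T$. The function $Y\mapsto O_Y(g)$ is then the average of the conjugates of $g$, and it defines a stable distribution. On the regular elliptic set, the Fourier transform of this distribution is given by $Y\mapsto O_Y(\hat g)$. The Fourier transform of a stable distribution is stable \cite[Cor.~1.6]{Wal97}, which proves the claim.

Write $g_1$ as a nonnegative combination of characteristic functions of cosets of lattices. Then $\hat g$ is a positive combination of finitely many functions $e(-\langle X_i,Y\rangle)\mathbf 1_{L_i}(Y)$, where the term coming from $g_0$ has $(X_i,L_i)=(up^{-j}X,L)$. Let $n$ be large. By the Campbell--Hausdorff formula, each $\exp(p^nL_i)$ is a subgroup of $U_p$, and $\exp(p^nY)\mapsto e(\langle X_i,Y\rangle)$ is a character of it. For the same reason
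\[
\psi(\exp p^nY)=\langle X,Y\rangle\bmod p^m
\]
defines a homomorphism on $J=\exp(p^nL)$. We take one such $n$ for all $\omega$, and put $\varphi(\exp p^nY)=\hat g(Y)$. This function is stable cuspidal, because the exponential map respects conjugacy and stable conjugacy near the origin. It is a positive combination of idempotents, one of which is the idempotent of $(J,\omega\circ\psi)$. A positive multiple of it has the required property.
\end{proof}

\subsection{Transfers with positive trace}\label{ss:positive}

At the ramified places we have no information about the local components. The following proposition prevents them from cancelling.

\begin{prop}\label{prop:positive}
Let $G$ be quasi-split over $F$, let $H$ be a quasi-split endoscopic group, and let $U\subset H(F)$ be a compact open subgroup. There are a test function $f$ on $G(F)$ and a transfer $f'$ of $f$ such that $\tr\pi(f')\ge0$ for all irreducible $\pi$, with strict inequality if $\pi^U\neq0$.
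\end{prop}

\begin{proof}
The statement does not depend on the normalization of $\Delta$, which we fix as follows. Choose a pinning of $G$, with Borel subalgebra $\mathfrak b$, and let $X_-$ be the sum of the negative simple root vectors. Call $\Delta$ \emph{normalized} if $\Delta/\Delta_{IV}=1$ at the related pairs $(\exp X,\exp Y)$ with $X$ near zero and $Y\in X_-+\mathfrak b(F)$. Such a normalization exists by \cite[Thm.~5.1]{Kot99}.

We next recall how transfer interacts with normalized Jacquet modules $r_P$. Let $P=MN$ be a standard parabolic subgroup of $G$, and let $A_M$ be the split center of $M$. Consider the $F$-embeddings $j:A_M\to H$ that come from admissible isomorphisms of maximal tori. There are finitely many up to conjugacy. Each $j$ determines a parabolic subgroup $P_j$ of $H$, whose Levi factor $M_j$ is the centralizer of $j(A_M)$. The group $M_j$ is an endoscopic group of $M$, and the restriction of $\Delta/\Delta_{IV}$ defines a transfer factor for it. Let $\Theta$ be a stable linear combination of irreducible characters of $H(F)$. Then the distribution $\mathrm{Tran}\,\Theta:f\mapsto\Theta(f')$ is a linear combination of characters of $G(F)$, each $r_{P_j}\Theta$ is stable, and
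\begin{equation}\label{eq:hiraga}
r_P(\mathrm{Tran}\,\Theta)=\sum_j\mathrm{Tran}(r_{P_j}\Theta).
\end{equation}
See \cite[\S6]{Art96} and \cite[Thm.~5.6]{Hir04}. The restricted transfer factors are normalized. Indeed, let $X_-^M$ and $\mathfrak b_M$ be the analogues of $X_-$ and $\mathfrak b$ for $M$. If $Y\in X_-^M+\mathfrak b_M(F)$ is $G$-regular, then it is conjugate under the unipotent radical opposite to $N$ to $Y+X_--X_-^M$, which lies in $X_-+\mathfrak b(F)$.

Only finitely many Bernstein components of $H(F)$ have $U$-invariants. So it suffices to find a pair $(f,f')$ such that $f'$ has nonnegative trace everywhere and positive trace on one given component $\mathfrak s$. Let $M'$ be the Levi subgroup carrying the cuspidal support of $\mathfrak s$. Transfer an elliptic maximal torus of $M'$ to $G$, and let $M$ be the centralizer of its split part. We may take $M$ to be standard. Then $M'=M_{j_0}$ for some $j_0$, and $M'$ is an elliptic endoscopic group of $M$.

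By the trace Paley--Wiener theorem \cite{BDK86}, there is a function $\varphi$ on $M'(F)$ with trace $1$ on the supercuspidal representations that induce to $\mathfrak s$, and trace $0$ on all other irreducible representations. It is cuspidal. Let $\varphi^M$ be as in Theorem~\ref{thm:adjoint}, and let $\varphi_j=\sum_a\eta_a\cdot(\varphi\circ a)$ be its transfer to $M_j$. Since all the transfer factors are normalized, each $\eta_a$ takes the value $1$ near the identity, so it is a character. Hence $\varphi_j$ has nonnegative trace on every irreducible representation, and the trace of $\varphi_{j_0}$ is at least that of $\varphi$.

By \cite{BDK86} again, there are functions $f$ and $f'$ such that
\[
\tr\Pi(f)=\tr(r_P\Pi)(\varphi^M),\qquad\tr\pi(f')=\sum_j\tr(r_{P_j}\pi)(\varphi_j)
\]
for all irreducible representations $\Pi$ of $G(F)$ and $\pi$ of $H(F)$. By \eqref{eq:hiraga}, we have $(\mathrm{Tran}\,\Theta)(f)=\Theta(f')$ for every stable $\Theta$. The stable orbital integrals of a function are determined by its values on such $\Theta$ \cite[\S6]{Art96}, so $f'$ is a transfer of $f$. All traces of $f'$ are nonnegative. If $\pi$ belongs to $\mathfrak s$, then $r_{P_{j_0}}\pi$ is nonzero and its constituents induce to $\mathfrak s$, so $\tr\pi(f')>0$.
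\end{proof}

\subsection{A split place and the real place}\label{ss:split}

To remove the singular terms from the trace formula we use Labesse's elementary functions \cite{Lab90}.

\begin{lemma}\label{lem:elementary}
Suppose that $G$ and $H$ are split over $\Q_q$ and that $\xi$ is unramified. For each $\nu\in X_*(\bT)$ that is strictly dominant for $G$, there are Iwahori-bi-invariant functions $e_\nu$ on $G(\Q_q)$ and $e'_\nu$ on $H(\Q_q)$ with the following properties.
\begin{enumerate}
\item Both are supported on strongly $G$-regular elements, and $e'_\nu$ is a transfer of $e_\nu$.
\item For each irreducible representation $\pi$ of $H(\Q_q)$, the function $\nu\mapsto\tr\pi(e'_\nu)$ is a finite sum of characters of $X_*(\bT)$. The sum is nonempty if $\pi$ is spherical.
\end{enumerate}
\end{lemma}

\begin{proof}
For regular $\nu$, let $e^G_\nu$ be a positive multiple of the characteristic function of the Iwahori double coset of $\nu(q)$. Every element of this double coset is conjugate to an element of $\nu(q)\bT(\Z_q)$. By \cite{Cas77}, the multiple can be chosen so that $\tr\pi(e^G_\nu)=\sum_\eta\eta(\nu(q))$. Here $\eta$ runs over the unramified constituents of the normalized Jacquet module of $\pi$ for the Borel subgroup determined by $\nu$. Taking $\pi$ in the principal series shows that the normalized orbital integral of $e_\nu^G$ is $1$ on $\nu(q)\bT(\Z_q)$. Define $e^H_\nu$ in the same way.

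On the split torus, stable classes are conjugacy classes, and $\Delta/\Delta_{IV}$ is a constant multiple of an unramified character $\theta$. So
\[
e'_\nu=\sum_w\theta\big(w\nu(q)\big)\,e^H_{w\nu}
\]
is a transfer of a constant multiple $e_\nu$ of $e^G_\nu$. The sum runs over the elements of the Weyl group of $G$ that carry the dominant chamber of $G$ into that of $H$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:real}
Suppose that $F=\R$, that $G(\R)$ is compact, and that $H^*(\R)$ has a compact maximal torus. There is a virtual character $\sD$ of $H$, dividing $\prod_{\alpha\in\Phi\smallsetminus\Phi_H}(1-e^\alpha)$ in $\C[\bT]$, such that $\Delta(\gamma,\delta)=\sD(\gamma)$ for all related pairs.
\end{lemma}

\begin{proof}
Fix an admissible embedding in $G$ of the compact torus $T\subset H^*$, and let $\delta$ be the image of $\gamma\in T(\R)$. Use the $\chi$-data $z/|z|$ on the positive roots. By the definitions in \cite[\S3]{LS87}, the product $\Delta_{II}\Delta_{IV}$ is a constant multiple of $\prod(\alpha(\gamma)-1)$, taken over the positive roots outside $\Phi_H$. The remaining terms give a constant times a continuous character of $T(\R)$, which is algebraic because $T(\R)$ is compact. This defines $\sD\in\C[\bT]$. Stably conjugate elements of $G(\R)$ are conjugate, so $\Delta(\gamma,\delta)$ depends only on the stable class of $\gamma$. Hence $\sD$ is invariant under $W_H$.
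\end{proof}

\section{Comparison of trace formulas}\label{s:trace}

Our aim in this section is to prove Proposition~\ref{prop:comparison}. Only strongly regular elliptic classes will occur. We use Tamagawa measures, and we give volume one to the groups of real points and to the $K_v$ for $v\notin S$. Tamagawa numbers are denoted by $\tau$.

\subsection{The stable terms}\label{ss:stable}

\begin{lemma}\label{lem:stable}
Let $G$ be definite.
\begin{enumerate}
\item Let $\gamma\in G^*(\Q)$ be strongly regular and elliptic at $p$. If it is stably conjugate to an element of $G(\A)$, then it is stably conjugate to an element of $G(\Q)$.
\item Let $f=\prod_vf_v$ be a test function on $G(\A_f)$. Suppose that $f_p$ is stable cuspidal and that some $f_q$ is supported on strongly regular elements. Then, for every virtual character $\chi$,
\[
\tr\big(f\mid\cA(G,\chi)\big)=\tau(G)\sum_\gamma\chi(\gamma)\prod_{v<\infty}SO_\gamma(f_v),
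\]
where $\gamma$ runs over the strongly regular stable classes in $G^*(\Q)$ that are elliptic at $\infty$ and at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the pre-stabilization of the regular elliptic terms \cite[\S\S6.3--6.4]{KS99}. Let $T=T_\gamma$. There is a finite group $\mathfrak K\subset(\hat T/Z(\hat G))^\Gamma$ such that each $G(\A)$-class $\delta$ stably conjugate to $\gamma$ has an obstruction $\obs(\delta)$ in the dual of $\mathfrak K$. It vanishes if and only if the class meets $G(\Q)$. The contribution of the stable class of $\gamma$ to \eqref{eq:selberg} is
\[
\tau(G)\,\chi(\gamma)\sum_{\kappa\in\mathfrak K}\ \sum_\delta\langle\obs(\delta),\kappa\rangle\,O_\delta(f).
\]
Since $T$ is elliptic at $p$, the group $\mathfrak K$ embeds in the dual of the group of conjugacy classes in the stable class of $\delta_p$. Changing $\delta_p$ changes $\obs(\delta)$ through the resulting surjection. This proves (1). It also shows that the terms with $\kappa\neq1$ vanish when $f_p$ is stable cuspidal. Each stable class in $G(\R)$ is a single conjugacy class, and (2) follows.
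\end{proof}

\subsection{Choice of test functions, and the case of inner forms}\label{ss:choice}

Assume (I) or (II). Let $S_0$ be a finite set of primes different from $p$ such that $G$, $H$, $\xi$ and $U$ are unramified outside $S_0\cup\{p\}$. Choose a further prime $q$ at which $G$ and $H$ are split, and put $S=S_0\cup\{p,q\}$.

In case (I) all transfer factors are taken to be $1$. In case (II) we normalize $\Delta_v$ for $v\notin S$ as in the fundamental lemma, and arbitrarily at the other places except $p$. By the product formula \cite[\S6.4]{LS87}, we can then normalize $\Delta_p$ so that
\begin{equation}\label{eq:product}
\prod_v\Delta_v(\gamma,\delta)=1
\end{equation}
for all related $\gamma\in H^*(\Q)$ and $\delta\in G(\Q)$.

For $v\in S_0$ we choose matching functions $f_v$ on $G(\Q_v)$ and $f'_v$ on $H(\Q_v)$. In case (I), we let $f'_v$ be the idempotent of $U_v$, and $f_v$ a transfer of it to the quasi-split group $G(\Q_v)$. In case (II), we apply Proposition~\ref{prop:positive} to $U_v$. With $e_\nu$ and $e'_\nu$ as in Lemma~\ref{lem:elementary}, put
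\[
f_\nu=e_\nu\prod_{v\in S_0}f_v,\qquad f'_\nu=e'_\nu\prod_{v\in S_0}f'_v .
\]
These functions are bi-invariant under tame levels $U'$ of $G$ and $U_1\subset U$ of $H$ that do not depend on $\nu$.

The sum in Proposition~\ref{prop:comparison}(1) is, as a function of $\nu$, a nonempty combination of characters of $X_*(\bT)$ with positive coefficients. The strictly dominant cocharacters form a semigroup which generates $X_*(\bT)$. By linear independence of characters, the sum does not vanish identically on this semigroup. This proves (1).

Now assume (I), and let $\varphi$ be stable cuspidal on $H(\Q_p)$. The function $\varphi^G$ of Theorem~\ref{thm:adjoint} is stable cuspidal and has the same stable orbital integrals as $\varphi$. By Lemma~\ref{lem:stable} for $G$ and for $H$, the function $\tau(H)\tau(G)^{-1}f_\nu\varphi^G$ satisfies Proposition~\ref{prop:comparison}(2) with $\sD=1$.

\subsection{Isolating one endoscopic group}\label{ss:isolate}

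Assume (II). The elliptic maximal tori of $G$ and of $H$ over $\Q_p$ are then anisotropic. The connectedness of the centralizer of $s$ enters through the next lemma. For a maximal torus $T\subset G$, we say that $\kappa\in\hat T$ has \emph{type $s$} if it is conjugate to $s$ under the standard embeddings $\hat T\to\hat G$.

\begin{lemma}\label{lem:bijection}
Let $F$ be $\Q$ or $\Q_p$, and let $\delta\in G(F)$ be strongly regular. Then $\gamma\mapsto\kappa_\gamma$ is a bijection from the stable classes in $H^*(F)$ related to $\delta$ onto the elements of type $s$ in $\hat T_\delta^\Gamma$.
\end{lemma}

\begin{proof}
The admissible isomorphisms $j:T_\delta\to\bT$ over $\overline F$ form a torsor under the Weyl group of $G$. The stabilizer of $s$ in that group is $W_H$, and the stabilizer of $j(\delta)$ is trivial. So the class of $j$ modulo $W_H$ is determined by $\hat\jmath(s)$, and also by the image of $j(\delta)$ in $\bT/W_H$. The resulting bijection between elements of type $s$ and points of $\bT/W_H$ related to $\delta$ is Galois equivariant, because $s$ is fixed by the Galois action attached to $H$. Finally, since $H^*$ is quasi-split, the strongly regular $F$-points of $\bT/W_H$ are the strongly regular stable classes in $H^*(F)$.
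\end{proof}

Let $\mathcal Z$ be the finite set of classes $z\in H^1(\Q,G)$ that are trivial at every place other than $p$. For each of them we choose a pure inner twist $G_z$ and a trivialization of its cocycle over the ad\`eles away from $p$. Then $G_z$ is definite, and $G_z(\A_f^p)$ is identified with $G(\A_f^p)$. Let $U_z$ correspond to $U'$.

Let $\varphi$ be stable cuspidal on $H(\Q_p)$. Every elliptic $\delta'\in G_z(\Q_p)$ is stably conjugate to some $\delta\in G(\Q_p)$, and has an invariant $\inv(\delta,\delta')\in H^1(\Q_p,T_\delta)$. Formula \eqref{eq:equivariance} then defines a transfer factor for $G_z$ on elliptic elements \cite[\S2.2]{Kal11}. (In that reference the base group is quasi-split, but this is used only to produce $\delta$.) For elliptic $T_\delta$, the map $H^1(\Q_p,T_\delta)\to H^1(\Q_p,G)$ is a surjection of finite groups \cite[\S10]{Kot86}. So $|H^1(\Q_p,T_\delta)|/d(\delta')$ is constant. By Theorem~\ref{thm:adjoint}, there is therefore a cuspidal function $\varphi_z$ on $G_z(\Q_p)$ whose orbital integral at the element with invariant $x$ is
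\begin{equation}\label{eq:Op}
O_p(x):=|H^1(\Q_p,T_\delta)|^{-1}\sum_\gamma\langle x,\kappa_\gamma\rangle\,\Delta_p(\gamma,\delta)^{-1}SO_\gamma(\varphi).
\end{equation}
Note that $\kappa_\gamma^2=1$, because $s^2=1$.

\begin{prop}\label{prop:isolate}
Let $\sD$ be as in Lemma~\ref{lem:real}. For all $g\in\cH^S(G)$,
\[
\tau(H)\sum_{z\in\mathcal Z}\tr\big(g\,f_\nu\,\varphi_z\mid\cA(G_z)\big)=\tr\big(\xi^*(g)\,f'_\nu\,\varphi\mid\cA(H,\sD)\big).
\]
\end{prop}

\begin{proof}
We may assume that $g$ is a product. For finite $v\neq p$, write $f_v$ and $f'_v$ for the components of $gf_\nu$ and of $\xi^*(g)f'_\nu$, and put $f'_p=\varphi$. The classes that contribute on the left are strongly regular, and elliptic at $\infty$ and at $p$. As $G$ is quasi-split at all other places, Lemma~\ref{lem:stable}(1) shows that each of them is stably conjugate to some $\delta\in G(\Q)$. Fix $\delta$ and put $T=T_\delta$. The rational conjugacy classes stably conjugate to $\delta$, in all pure inner twists of $G$, are parametrized by $H^1(\Q,T)$.

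For $v\neq p$ and $x\in H^1(\Q_v,T)$, put $O_v(x)=0$ if $x$ is nontrivial in $H^1(\Q_v,G)$. Otherwise, let $O_v(x)$ be the orbital integral of $f_v$ over the class with invariant $x$, where $f_\infty=1$. Define $O_p$ by \eqref{eq:Op}. The contribution of the stable class of $\delta$ to $\sum_z\tr(gf_\nu\varphi_z)$ is then
\[
\tau(T)\sum_{x\in H^1(\Q,T)}\ \prod_vO_v(x_v).
\]
By Tate--Nakayama duality, the image of $H^1(\Q,T)$ in $\bigoplus_vH^1(\Q_v,T)$ is the annihilator of the finite group $\hat T^\Gamma$. The kernel of this map has order $|\hat T^\Gamma|/\tau(T)$, by Ono's formula. So the contribution equals
\[
\sum_{\kappa\in\hat T^\Gamma}\ \prod_vO_v^\kappa,\qquad O_v^\kappa=\sum_{x\in H^1(\Q_v,T)}\langle x,\kappa\rangle\,O_v(x).
\]

Since $T$ is anisotropic at $p$, the dual of $H^1(\Q_p,T)$ is the full group of local Galois invariants in $\hat T$. By \eqref{eq:Op} and Lemma~\ref{lem:bijection} over $\Q_p$, we have $O_p^\kappa=0$ unless $\kappa$ has type $s$. In that case $\kappa=\kappa_\gamma$ for a unique stable class $\gamma$ in $H^*(\Q)$, by Lemma~\ref{lem:bijection} over $\Q$, and
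\[
O_v^\kappa=\Delta_v(\gamma,\delta)^{-1}SO_\gamma(f'_v)\qquad\text{for all finite }v.
\]
At $p$ this follows from \eqref{eq:Op}. At the other primes it follows from \eqref{eq:equivariance}, as $f'_v$ is a transfer of $f_v$. Moreover $O_\infty^\kappa=1$. By \eqref{eq:product} and Lemma~\ref{lem:real}, the product of the $O_v^\kappa$ is $\sD(\gamma)\prod_{v<\infty}SO_\gamma(f'_v)$.

Now let $\delta$ vary. By Lemma~\ref{lem:stable}(1), each strongly $G$-regular stable class $\gamma$ in $H^*(\Q)$ that is elliptic at $\infty$ and at $p$ occurs exactly once. The support of $e'_\nu$ is strongly $G$-regular, so the result follows from Lemma~\ref{lem:stable}(2) for $H$.
\end{proof}

Taking $f_z=\tau(H)f_\nu\varphi_z$ completes the proof of Proposition~\ref{prop:comparison}.

\section{The weights of a Hecke eigensystem}\label{s:weights}

It remains to prove Proposition~\ref{prop:weights}. We realize each classical factor of $H$ inside a Levi subgroup of a larger group, and recover the weight from the functional equation of Eisenstein series.

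\subsection{Two lemmas on algebraic modular forms}\label{ss:two-lemmas}

In this subsection, $M'$ is a connected reductive group over $\Q$ whose derived group $H_1$ is definite. Its connected center $Z$ is arbitrary. We only consider representations $V$ of the adjoint group.

\begin{lemma}\label{lem:determination}
Let $\cU'\subset M'(\A_f)$ be a compact open subgroup. There is a finite set $\Sigma$ of primes outside $S$ such that any two eigensystems in $\bigoplus_V\cA(M',V)^{\cU'}$ that agree at the primes of $\Sigma$ agree at all primes outside $S$.
\end{lemma}

\begin{proof}
We may assume that $\cU'=U'\times U'_p$. Put $K=U'_p\times U'_p$. Let $\mathcal C$ be the space of continuous $\Q_p$-valued functions on $M'(\A_f)^2$ that are left invariant under $M'(\Q)^2$ and right invariant under $U'\times U'$. By finiteness of class numbers, $\mathcal C$ is a closed $K$-stable subspace of $C(K,\Q_p)^r$ for some $r$. The closed $K$-stable subspaces of $C(K,\Q_p)^r$ are determined by their annihilators in $\Z_p[[K]][1/p]^r$. The ring $\Z_p[[K]]$ is Noetherian \cite{Laz65}, so these subspaces satisfy the descending chain condition.

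For finite $\Sigma$, let $\mathcal C_\Sigma\subset\mathcal C$ be the common kernel of the operators $t\otimes1-1\otimes t$, where $t$ runs over the spherical double coset operators at the primes of $\Sigma$. Choose $\Sigma$ with $\mathcal C_\Sigma$ minimal. Then $\mathcal C_\Sigma$ is killed by the corresponding operators at all primes outside $S$. Given two eigenforms, take the exterior product of nonzero functions \eqref{eq:avatar} attached to them. If their eigensystems agree at $\Sigma$, this product lies in $\mathcal C_\Sigma\otimes\Qpbar$, and so they agree outside $S$.
\end{proof}

\begin{lemma}\label{lem:extension}
For every compact open subgroup $\cU_1\subset H_1(\A_f)$ there is a compact open subgroup $\cU'\subset M'(\A_f)$ such that, for all $V$, each form in $\cA(H_1,V)^{\cU_1}$ is the restriction of a form in $\cA(M',V)^{\cU'}$.
\end{lemma}

\begin{proof}
Choose a compact open subgroup $\cU'_0$ with $\cU'_0\cap H_1(\A_f)\subset\cU_1$, and let $C$ be the torus $M'/H_1$. The image of $Z(\Q)\cap\cU'_0$ in $C(\Q)$ is an arithmetic subgroup. By Chevalley's theorem \cite{Che51}, it contains $C(\Q)\cap\cU_C$ for some compact open subgroup $\cU_C\subset C(\A_f)$. Let $\cU'$ be the preimage of $\cU_C$ in $\cU'_0$.

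Extend a form $\phi$ by setting $\tilde\phi(\gamma hu)=\gamma\phi(h)$ on $M'(\Q)H_1(\A_f)\cU'$, and $\tilde\phi=0$ elsewhere. To see that this is well defined, suppose that $\gamma hu=h'$ with $h,h'\in H_1(\A_f)$. The image of $\gamma$ lies in $C(\Q)\cap\cU_C$, so $\gamma=\gamma_1\epsilon$ with $\gamma_1\in H_1(\Q)$ and $\epsilon\in Z(\Q)\cap\cU'_0$. Then $h'=\gamma_1h\,\epsilon u$, and $\epsilon u\in\cU_1$. As $\epsilon$ acts trivially on $V$, we get $\phi(h')=\gamma_1\phi(h)=\gamma\phi(h)$.
\end{proof}

\subsection{Plancherel measures}\label{ss:plancherel}

\begin{lemma}\label{lem:plancherel}
Let $\mathcal G$ be a $\Q$-simple group of $\Q$-rank one, with minimal parabolic subgroup $P=MN$. Consider the cuspidal automorphic representations $\Pi$ of $M(\A)$ that are unramified outside $S$ and have prescribed Satake parameters there. Only finitely many infinitesimal characters occur among their components $\Pi_\infty$.
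\end{lemma}

\begin{proof}
Let $\varpi$ be the sum of the absolute roots in $N$, and write $\Pi_u=\Pi\otimes|\varpi|^u$ for $u\in\C$. For each place $v$, the composite of the standard intertwining operators
\[
\mathrm{Ind}_P\,\Pi_{v,u}\longrightarrow\mathrm{Ind}_{\overline P}\,\Pi_{v,u}\longrightarrow\mathrm{Ind}_P\,\Pi_{v,u}
\]
is a nonzero meromorphic scalar $\mu_v(u)^{-1}$. The composite of the two global intertwining operators is the identity \cite[IV.1.10]{MW95}. On vectors that are spherical outside $S$, each global operator is the product of the local operators at $S\cup\{\infty\}$ and a scalar. By the Gindikin--Karpelevich formula, this scalar is the continuation of an Euler product that depends only on the Satake parameters. Hence $\prod_{v\in S\cup\{\infty\}}\mu_v(u)$ is the same for all our $\Pi$.

Let $\mathcal E$ be the field of meromorphic functions generated over $\C$ by the exponentials $e^{au}$ with $a\in\C$. For finite $v$, the function $\mu_v$ is rational in $v^{-u}$ \cite[IV.3]{Wal03}, so it lies in $\mathcal E^\times$. At infinity, embed $\Pi_\infty$ in a principal series of $M(\R)$. Then $\mu_\infty$ is a product of Plancherel densities for groups of real rank one. Each of these is a product of linear factors, one for each absolute root involved, possibly multiplied by a tangent or cotangent \cite{KS71}. If $\lambda$ is the infinitesimal character of $\Pi_\infty$, it follows that
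\[
\mu_\infty\in P_\lambda\cdot\mathcal E^\times,\qquad P_\lambda(u)=\prod_\beta\langle\lambda+u\varpi,\beta^\vee\rangle,
\]
where $\beta$ runs over the absolute roots in $N$.

For two of our representations we thus have $P_\lambda/P_{\lambda'}\in\mathcal E$. The functions $u^je^{au}$ are linearly independent, so this ratio is constant. Since $\langle\varpi,\beta^\vee\rangle>0$, the zeros of $P_\lambda$ leave finitely many possibilities for each $\langle\lambda,\beta^\vee\rangle$. The coroots $\beta^\vee$ span the Cartan subalgebra, so there are finitely many $\lambda$.
\end{proof}

\subsection{Finiteness of weights}\label{ss:finiteness}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Let $\phi$ be an eigenform of weight $\mu$ as in the statement. We must show that there are finitely many possibilities for the restriction of $\mu$ to the connected center $Z_H$, and to each $\Q$-simple factor $H_1$ of $H_{\mathrm{sc}}$ that is neither exceptional nor trialitarian. We are free to enlarge $S$ in a way that does not depend on $\mu$.

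We may assume that $Z_H(\A_f)$ acts on $\phi$ by a character $\omega$. Let $\gamma\in Z_H(\Q)$ have its $S$-component in $\cU$. Then $\mu(\gamma)=\prod_{v\notin S}\omega_v(\gamma)$. Each $\omega_v$ is determined by the Satake parameter, so this product takes finitely many values as $\phi$ varies. Tori are unirational, so such elements $\gamma$ are Zariski dense in $Z_H$, and finitely many of them generate a Zariski dense subgroup. This settles the center.

By Weil's classification, $H_1$ is the simply connected group attached to an anisotropic hermitian or skew-hermitian space over a division algebra $D$ with involution. Add a hyperbolic plane to this space, and let $\mathcal G$ be the corresponding simply connected group over $\Q$. It has $\Q$-rank one. The derived group of its minimal Levi subgroup $M$ is $H_1\times H_2$, where $H_2$ is the restriction of scalars of $\mathrm{SL}_1(D)$. Put $M'=M/H_2$, so that the derived group of $M'$ is $H_1$.

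Since $\mu\in\Lambda+\Z\Phi_H$, the restriction of $V_\mu$ to $H_1$ is a multiple of an irreducible representation $V$ of the adjoint group. Choose representatives $g_i\in H(\Q_S)$ of $H(\Q)\backslash H(\A_f)/\cU$. One of the functions $x\mapsto\phi(xg_i)$ on $H_1(\A_f)$ is nonzero. By \S\ref{ss:global}, it gives an eigenform in $\cA(H_1,V)^{\cU_1}$, with $\cU_1$ independent of $\mu$, whose Satake parameters are the images of those of $\phi$. By Lemma~\ref{lem:extension} and the Hecke equivariance of restriction, there is an eigenform $\phi'\in\cA(M',V)^{\cU'}$ whose Satake parameters have the same images in ${}^LH_1$. The level $\cU'$ is independent of $\mu$.

We may take $\phi'$ to have a central character. This is a character of the finite group $Z(\Q)\backslash Z(\A_f)/(Z(\A_f)\cap\cU')$, where $Z$ is the connected center of $M'$. Since $H_1\times Z\to M'$ is an isogeny, the Satake parameter of $\phi'$ at each $v\notin S$ lies in a finite set independent of $\mu$. By Lemma~\ref{lem:determination}, only finitely many eigensystems arise in this way.

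Finally, $M(\A_f)\to M'(\A_f)$ is surjective, because $H_2$ is simply connected. So $\phi'$ pulls back to a nonzero form on $M$. As $M$ is anisotropic modulo its center, this form gives a cuspidal representation $\Pi$ with $\Pi_\infty=V^\vee$, whose Satake parameters are determined by those of $\phi'$. Lemma~\ref{lem:plancherel} leaves finitely many possibilities for $V$.
\end{proof}

\end{document}
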